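\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\eu}{\mathfrak v}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\tcof}{tcof}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\GH}{GH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title[Perturbative invariants of $4$-manifolds]{Perturbative invariants and diffeomorphisms of simply connected $4$-manifolds}
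\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every closed simply connected smooth $4$-manifold $M$ we realize the graph homology of $M$, outside a part of at most exponential size, by perturbative invariants of smooth bundles over spheres. In the appendix we show that this graph homology grows super-exponentially. Hence so do the rational homotopy groups of the diffeomorphism group of $M$.
\end{abstract}

\maketitle

\section*{Introduction}

This article is about the values taken by perturbative invariants in dimension four. In \cite{Ma} the factorization complex of a Weyl $n$-algebra is used to attach invariants to manifolds. As in \cite{AS, Ko}, they are sums over graphs of integrals of products of propagators. For $n=4$ these integrals have positive degree, so they are invariants of families, and one wants to know which classes of graphs occur for smooth families.

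Let $M$ be a closed simply connected smooth $4$-manifold and $M^\circ$ the complement of an open ball. Graphs with hairs labelled by $H^2(M)$ form a complex. Its homology $\GH_{w,q}(M)$ is graded by a weight $w$ and a degree $q$, and lies in the range $w/2\le q\le w+1$. For $q\ge3$ the integrals give a map
$$
I\colon \pi_q(B\Diff_\partial(M^\circ))\otimes\R\to\bigoplus_w\GH_{w,q}(M).
$$
We prove that \emph{the image of $I$ contains $\GH_{w,q}(M)$ whenever $q\le w-2$} (Theorem~\ref{main}). The three remaining diagonals grow at most exponentially, while the whole homology grows much faster. It follows that \emph{for every such $M$ and every $\alpha<1/2$}
$$
\dim\pi_q(\Diff(M))\otimes\Q>q^{\alpha q}\quad\text{\emph{for infinitely many} }q
$$
(Theorem~\ref{growth}). Nothing is assumed about the smooth structure. In particular, $\Diff(M)$ never has the rational homotopy groups of a Lie group, or of the monoid of homotopy equivalences of $M$.

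The closest earlier result is due to Watanabe \cite{Wa}, who realized trivalent graphs for $M=S^4$. Lin and Xie \cite{LX} studied the images of his families in some other $4$-manifolds. Botvinnik and Watanabe \cite{BW} treat vertices of higher valence, for discs whose dimension is large compared with the valences. Gauge theory gives large homotopy groups for particular $4$-manifolds, see the survey \cite{Kn}. We do not decide which classes on the three remaining diagonals are realized. The top one contains the cubic form of a bundle over $S^2$, which is subject to gauge-theoretic constraints \cite{Ba}.

The proof stabilizes $M$ by copies of $S^2\times S^2$, where the graph classes die, and then removes $2$-discs to return to $M$. In high dimensions such a step is controlled by embedding calculus, compare \cite{KR, KK}. Here the discs have codimension two and the convergence theorem does not apply. The new idea is to cover the stabilized manifold by pieces in which the discs have dual spheres in the boundary, apply the light bulb trick \cite{Ga, KT} in each piece, and descend.

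In the first section we define the graph complexes and recall two computations, from \cite{FNW} and from \cite{LV, CW}.

In the second section we define the invariants. This follows \cite{Ko, CW}, with a variant of the Euler structures of \cite{Ma} that covers manifolds which are not spin.

In Section~\ref{local} we make the invariants functorial for inclusions of submanifolds. The construction is modelled on the factorization complex and the collapse morphism of \cite{Ma}, and uses short-range propagators as in \cite{Co}.

Section~\ref{descent} contains the descent argument, which does not involve graphs. The main theorems are proved in the last section. The Appendix estimates the size of graph homology; for $S^4$ its growth was found by Borinsky \cite{Bo}.

Coefficients are real unless indicated, and $[n]=\{0,\dots,n\}$. All fibres, limits and colimits are homotopy ones. We write $\tfib$ and $\tcof$ for the total fibre and cofibre of a cube. For a $k$-cube of complexes $\tfib=\Sigma^{-k}\tcof$. A complex is \emph{$c$-connective} if it has no homology below degree $c$.

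\section{Graph complexes}

\subsection{Definition}

A \emph{graph} is finite and connected. It has $v\ge1$ vertices, $e$ edges, and $h$ \emph{hairs}, that is, half-edges attached to vertices. Loops and multiple edges are allowed, and valence counts hairs. The \emph{loop order} is $\ell=e-v+1$ and the \emph{weight} is
$$
w=2\ell-2+h=\sum_{x}(\mathrm{valence}(x)-2).
$$
A graph is \emph{stable} if all valences are at least three.

\begin{definition}
Let $H$ be a finite-dimensional graded vector space in degrees $2$ and $3$, and let $\tau\in S^2H^2$. The complex $\cC(H,\tau)$ is spanned by stable graphs with ordered edges and with hairs labelled multilinearly by $H$, modulo isomorphisms. Edges are odd. The degree is $3e-4v$ plus the degrees of the labels. The differential is the sum of all contractions of edges with distinct ends and all \emph{cuts} of non-separating edges. A cut replaces an edge by two hairs labelled by $\tau$.
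\end{definition}

The differential preserves the weight, so $\cC=\bigoplus_{w\ge1}\cC_w$. A stable graph has $2e+h\ge3v$. Therefore
\begin{equation}
3e-4v\ge \ell-1-h,\qquad \deg\ge \ell-1+h\ge w/2.
\label{degree}
\end{equation}

For a closed simply connected oriented $4$-manifold $M$ let $\tau_M\in S^2H^2(M)$ be the inverse of the intersection form. We put
$$
\GH_{w,q}(M)=H^q(\cC_w(H^2(M),\tau_M))^*.
$$
For $M=S^4$ this is Kontsevich's even graph homology.

\subsection{Large rank}

The following is a version of the vanishing theorem of \cite{FNW}.

\begin{prop}
Let $H$ be concentrated in degree $2$. If the rank of $\tau$ is large compared with $w$, then $\cC_w(H,\tau)$ has no cohomology in degrees $\le w$.
\label{stable}
\end{prop}

\begin{proof}
Filter by the number of vertices, so that only cuts remain. Trees have degree at least $h-1=w+1$, so it suffices to show that the cohomology for cuts is concentrated in trees. We may fix and number the vertices and their half-edges, of which there are at most $3w$, and take coinvariants at the end.

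Write $H=E\oplus E'$ with $\tau\in S^2E$ non-degenerate. The hairs labelled by $E'$ take no part in the differential, and we fix them. Let $D$ be the set of the other half-edges. For $\dim E$ large, Weyl's decomposition says that for $D'\subset D$ the space $E^{\otimes D'}$ is the direct sum, over partial matchings $c$ of $D'$, of $\tau^{\otimes c}$ times the traceless tensors in the unmatched factors.

Thus a generator consists of a matching given by the edges, a disjoint matching $c$, and a traceless tensor. The differential moves an edge to $c$. It preserves the traceless tensor and the graph $\Gamma$ formed by both matchings. For fixed $\Gamma$ we obtain the augmented cochain complex of the simplicial complex of those sets $c$ of edges for which $\Gamma\setminus c$ is connected. These are the independent sets of a matroid, so the cohomology lies in the top dimension \cite{Bj}. There $\Gamma\setminus c$ is a tree.
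\end{proof}

\subsection{Marked points}

Let $H$ be concentrated in degree $2$. Denote by $\cA(k)$ the free graded commutative algebra on the following generators:
\begin{itemize}
\item stable graphs whose hairs are labelled by $H$ or by points $p_1,\dots,p_k$, the latter labels having degree $3$;
\item \emph{symbols} $\eta(p_i)$ of degree $2$, linear in $\eta\in H$, and $\omega_{ij}=\omega_{ji}$ of degree $3$, where $i=j$ is allowed.
\end{itemize}
We draw a monomial as a possibly disconnected graph with the $p_i$ as additional, \emph{marked} vertices. A hair labelled by $p_i$ is an edge ending at $p_i$, the symbol $\eta(p_i)$ is a hair at $p_i$, and $\omega_{ij}$ is an edge. The differential cuts every edge, and contracts every edge whose ends are distinct and not both marked.

The indecomposables of $\cA(0)$ are $\cC(H,\tau)$. Let $\cL(k)$ be the complex of indecomposables of $\cA(k)$ modulo symbols. It has an increasing filtration by weight, with associated graded $\cC(H\oplus\R^k,\tau)$, where $\R^k$ is in degree $3$.

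\begin{prop}[compare \cite{LV, CW}]
The cohomology of $\cA(k)\otimes_{\cA(k-1)}\R$ is $\R\oplus H\oplus\R^{k-1}$, represented by $1$, the $\eta(p_k)$, and the $\omega_{ik}$ with $i<k$.
\label{fibre}
\end{prop}

\begin{proof}
These elements are closed. The quotient by their span is $U\oplus U'$, where in $U$ the vertex $p_k$ is univalent and joined to an unmarked vertex, and in $U'$ it has valence at least two. The component $U\to U'$ of the differential contracts the edge at $p_k$. It is an isomorphism, so the quotient is acyclic.
\end{proof}

\section{Perturbative invariants}

\subsection{Propagator}

Let $N$ be a closed simply connected oriented $4$-manifold with a point $\infty$. Put $Y=N\setminus\infty$ and let $\bar Y$ be the real blow-up of $N$ at $\infty$. It is homotopy equivalent to a wedge of $2$-spheres. Denote by $C_v(N)$ the Fulton--MacPherson compactification \cite{AS} of the configuration space $\Conf_v(N)$, and by $C_v(\bar Y)$ the fibre of $C_{v+1}(N)\to N$ over $\infty$. For open $U\subset Y$ let $C_v(U)$ be the preimage of $U^v$ in $C_v(N)$.

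Let $\xi$ be the non-trivial oriented vector bundle of rank four over $S^2$. On its sphere bundle fix a closed $3$-form $\eu$ which is invariant under the antipodal map and has fibre integral one. A \emph{structure} on a $4$-manifold is an oriented bundle map from its tangent bundle to $\xi$. The pull-back of $\eu$, denoted by the same letter, plays the role of the Euler structure of \cite{Ma}. The map $S^2\to BSO(4)$ is $2$-connected, so structures extend over cells of dimension at most two. Fix a structure on $TN$ pulled back to $\bar Y$. Fix also a linear lift of $H^2(N)$ to closed forms with compact support in $Y$, so that $\tau_N$ becomes a form on $Y^2$.

\begin{definition}
A \emph{propagator} on $U$ is a symmetric $3$-form $\kappa$ on $C_2(U)$ such that $d\kappa$ is a smooth form on $U^2$, and the restriction of $\kappa$ to the sphere bundle over the diagonal is $\eu+\theta$ for some $\theta\in\Omega^3(U)$. A propagator $\omega$ on $Y$ is \emph{global} if $d\omega=\tau_N$, it extends to $C_2(\bar Y)$, and on the face $S^3\times\bar Y$ where one point is at infinity it is pulled back from $S^3$.
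\end{definition}

Here and below the signs are those dictated by Stokes' formula.

\begin{prop}
Global propagators exist. Given a propagator $\kappa$ near a compact set $K\subset Y$, one can choose a global $\omega$ such that $\omega-\kappa$ is smooth near $K\times K$.
\label{propagator}
\end{prop}

\begin{proof}
Let $\nu$ be a volume form on $N$ of integral one. The class of the diagonal vanishes on $C_2(N)$, so there is a symmetric form $\hat\omega$ with $d\hat\omega=\nu\otimes1+1\otimes\nu+\tau_N$. It has fibre integral one on the boundary. The form
$$
\hat\omega(x,y)-\hat\omega(x,\infty)-\hat\omega(y,\infty)
$$
has the required differential and behaviour at infinity. On the diagonal face its difference with $\eu$ has zero fibre integral and basic differential. Since $H^3(\bar Y)=H^4(\bar Y)=0$, this difference is a basic form plus $d\mu$. Extend $\mu$ symmetrically, with support near the diagonal face, and subtract $d\mu$.

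The forms on $C_2(U)$ with basic boundary value compute the cohomology of $U^2$, and the smooth forms on $U^2$ are a quasi-isomorphic subcomplex. So near $K\times K$ the form $\omega-\kappa$ is a smooth form plus $d\mu$, where $\mu$ is symmetric with basic boundary value. Subtract $d(\rho\mu)$ from $\omega$, where $\rho$ is a symmetric cut-off function on $Y^2$.
\end{proof}

\subsection{Integrals}
\label{integrals}

Consider a smooth bundle with fibre $Y$, trivialized near infinity. Suppose it has a fibrewise structure, closed forms on the total space lifting $H^2(N)$, and a fibrewise global propagator, all equal to the fixed ones on the faces at infinity. To a monomial of $\cA(k)$ assign a form on the fibrewise configuration space of $k$ points: put the propagator on the edges, $\theta$ on the loops and the labels on the hairs, and integrate over the unmarked vertices. We write $\langle\cA\rangle$ for the Sullivan realization of an algebra $\cA$.

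\begin{prop}
This is a morphism of dg algebras. For a single fibre, the resulting map $\Conf_k(Y)\to\langle\cA(k)\otimes_{\cA(0)}\R\rangle$ identifies $\pi_*(\Conf_k(Y))\otimes\R$ with the homotopy groups of the target.
\label{stokes}
\end{prop}

\begin{proof}
In Stokes' formula the differentials of the propagators give the cuts.

Consider a face where $a$ points collide in $Y$, and expand each edge between them as $\eu+\theta$. Each term contains an integral of a product of forms $\eu$, indexed by a possibly disconnected graph on $a$ vertices. It is taken over configurations in a fibre of $\xi$ modulo translations and dilations. For $a=2$ this gives the contractions. For $a\ge3$ it vanishes, as in \cite{Ko}. Indeed, if some vertex has valence at most one, the integrand is pulled back from a bundle with fibres of smaller dimension. If a vertex $x$ is bivalent with neighbours $y$ and $z$, the involution $x\mapsto y+z-x$ changes the sign. Otherwise the integral is a form on $S^2$ of degree at least $9a/2-(4a-5)>2$.

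If $a$ unmarked vertices go to infinity, any label from $H^2(N)$ at these vertices vanishes. If there is no such label, at least $3a/2$ edges meet them. These edges give $3$-forms pulled back from a manifold of dimension $4a-1$, so the face contributes nothing.

By Proposition~\ref{fibre}, the algebra $\cA(k)\otimes_{\cA(k-1)}\R$ is a Sullivan model of the complement of $k-1$ points in $Y$. This is the fibre of $\Conf_k(Y)\to\Conf_{k-1}(Y)$, and the last claim follows by induction.
\end{proof}

Take $N=M$, fix the data on it, and let $M^\circ$ be the complement of an open ball around $\infty$. The structures on $M^\circ$ which are fixed on the boundary form a space of sections. Its fibre is the frame bundle of $\xi$, which has rational homotopy only in degrees $2$ and $3$. As $H^j(M^\circ,\partial M^\circ)=0$ for $j<2$, this space has no rational homotopy above degree one. The spaces of choices of the forms have contractible components, since $H^{<2}_c(Y)=0$ and $H^{<4}_c(Y^2)=0$. So for $q\ge3$ the moduli space of bundles with such data has the same rational $\pi_q$ as $B\Diff_\partial(M^\circ)$. It maps to $\langle\cA(0)\rangle$ by Proposition~\ref{stokes}.

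\begin{definition}
For $q\ge3$ the \emph{perturbative invariant} is the induced map
$$
I\colon\pi_q(B\Diff_\partial(M^\circ))\otimes\R\to\pi_q\langle\cA(0)\rangle=\bigoplus_w\GH_{w,q}(M).
$$
\end{definition}

\section{Local complex}
\label{local}

\subsection{Definition}

A \emph{region} is a compact simply connected submanifold $X\subset Y$ of codimension zero. We shall use only finitely many of them. Choose, in this order, a large integer $w_0$, a much larger integer $e_0$, and a small $\varepsilon>0$. Fix a metric and let $X_{(r)}$ be the open $r\varepsilon$-neighbourhood of $X$. We take $\varepsilon$ so small that these are collar neighbourhoods for $r\le e_0+3$. Cutting off a global propagator, we get a propagator $\kappa_0$ supported on pairs of points at distance less than $\varepsilon$. In this section $\tau=d\kappa_0$.

A \emph{decorated graph} over an open set $U$ is a graph $\Gamma$ with ordered edges, not necessarily stable, together with a form $\alpha\in\Omega(U^h)$, one variable for each hair. Its degree is $3e-4v+|\alpha|$. Decorated graphs are linear in $\alpha$ and are taken modulo isomorphisms and one more rule: a hair may be erased if $\alpha$ is pulled back along the projection forgetting its variable.

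Let $d_0$ be the sum of the de Rham differential, the contractions, and the cuts of non-separating edges. A cut now multiplies $\alpha$ by $\tau$ in two new variables. Let $\delta$ be the sum of the cuts of separating edges; it takes values in the completed tensor square. Together they square to zero on disconnected graphs, so they define a shifted dg Lie coalgebra. Put
$$
I_0(\Gamma,\alpha)=\int_{C_v(Y)}\alpha\prod_{\text{edges}}\kappa_0,
$$
with $\theta$ on the loops. This is defined if $\alpha$ has compact support in at least one variable. The proof of Proposition~\ref{stokes} gives the Maurer--Cartan equation $I_0d_0+(I_0\otimes I_0)\delta=0$.

\begin{definition}
The complex $\cV(X)$ is the sum, over $e\le e_0$, of the spaces of decorated graphs with $e$ edges over $X_{(e+2)}$. Its differential is
$$
d=d_0+(I_0\otimes1+1\otimes I_0)\delta.
$$
Denote by $\g(X)$ the space of functionals on $\cV(X)$ which are continuous in $\alpha$.
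\end{definition}

The differential is well defined because the edges have length less than $\varepsilon$. Indeed, suppose a cut leaves graphs with $e_1$ and $e_2$ edges, and the new hair of the first lies in $X_{(e_1+2)}$. Then all vertices of the second lie in $X_{(e_1+e_2+3)}=X_{(e+2)}$.

The dual of $\delta$ makes $\g(X)$ a dg Lie algebra with bracket of degree $-1$. It is nilpotent since $e\le e_0$. It is covariant for inclusions of regions, and it depends only on the data near $X$.

\subsection{Weights}

\begin{prop}
The decorated graphs of weight at most $w$ span a subcomplex of $\cV(X)$. For $w\le0$ the complex $\gr_w\cV(X)$ has no cohomology above degree $2$. For $1\le w\le w_0$ its filtration by the number of edges gives a spectral sequence with second page $H(\cC_w(\bar H^*(X),[\tau]))$, up to terms whose degrees tend to $-\infty$ as $e_0$ grows.
\label{weights}
\end{prop}

\begin{proof}
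The operator $d_0$ preserves the weight, and the weights of the two pieces in $\delta$ add up to the original one. So the weight could increase only when $I_0$ is applied to a piece of weight $-1$, that is, a tree with no hair but the new one. If this tree has $v$ vertices, the result is a form of degree $1-v$. It is zero for $v>1$. For $v=1$ it is the constant $\int_y\tau(x,y)=\pm1$, and the new hair is erased. This proves the first claim.

In $\gr_w\cV(X)$ each hair carries forms modulo constants. Hence the first page is spanned by all graphs of weight $w$ with at most $e_0$ edges and labels in $\bar H^*(X)$. For $w\le0$ these are trees with at most two hairs and graphs with $\ell=1$, $h=0$, and their degrees are at most $2$. In general the degree is at most $4(\ell-1)-e+3h$. So the restriction $e\le e_0$ matters only in very negative degrees, and we ignore it.

The first differential consists of contractions, cuts of non-separating edges, and terms where $I_0$ is applied to a single vertex with one edge and at most one hair. Such a vertex replaces its label $\alpha$, which is $1$ if there is no hair, by $\int_y\tau(x,y)\alpha(y)$. By Stokes' formula, $\alpha\mapsto\int_y\kappa_0(x,y)\alpha(y)$ is a null-homotopy of the sum of this term and the contraction of the same edge. So these two terms cancel on the first page.

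It remains to see that for $w\ge1$ the stable graphs form a quasi-isomorphic subcomplex; the argument is as in \cite{Wi}. Filter by the loop order and by the number of vertices of valence at least three. There is at least one such vertex. The other vertices form strings, and the associated graded is a sum of coinvariants of tensor products of one complex for each string. A string with $k$ vertices is of one of three kinds:
\begin{itemize}
\item it joins vertices of valence at least three, and $k\ge0$;
\item it ends in a hair, and $k\ge0$;
\item it ends in a univalent vertex, and $k\ge1$.
\end{itemize}
For $k\ge1$ the differential from length $k$ to length $k-1$ is an alternating sum of $k+1$ equal terms in the first case, and of $k-1$ in the other two. It is an isomorphism for even $k$ and zero for odd $k$. So only $k=0$ survives, which leaves the stable graphs.
\end{proof}

Let $G(X)$ be the quotient of $\g(X)$ dual to the weights $\le w_0$. Let $G^{>w}(X)\subset G(X)$ consist of the functionals vanishing on weights $\le w$. We take $e_0$ so large that the exceptional terms of Proposition~\ref{weights} stay in negative degrees in all the finite limits and colimits below.

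\begin{prop}
Let $X_R$, $R\subset[u]$, be regions, where $X_R$ is obtained from $X_\emptyset$ by attaching disjoint families of handles, one family for each $r\in R$.
\begin{enumerate}
\item If $u\ge w+2$, then $\tfib_R G(X_R)/G^{>w}(X_R)$ is acyclic.
\item If all the handles have index three and $u\ge2$, then $\tfib_RG(X_R)$ has no homology in degrees $0\le i<u$.
\end{enumerate}
\label{cubes}
\end{prop}

\begin{proof}
Apply the spectral sequences above to the dual of the total cofibre. On the first page a graph with $h$ hairs has coefficients in the reduced cohomology of $\tcof_RX_R^{\wedge h}$. The cells of this space are products of $h$ cells containing a handle from each family. There are none if $h\le u$. Since $h\le w+2$ in weights $\le w$, this proves (1).

In (2) we have $h\ge u+1$, and the cells have dimension at least $2h+u+1$, because $X_\emptyset$ is simply connected. The reduction to stable graphs works with these coefficients, since the homotopy given by $\kappa_0$ is natural in $R$. By (\ref{degree}) the remaining degrees are at least $\ell+h+u\ge2u+1$. Passing to the total fibre lowers them by $u+1$.
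\end{proof}

\subsection{Collapse}

For a pointed space $Z$ let $\Theta(Z)$ be the underlying complex of Quillen's Lie model \cite{Q} of the universal cover of the base component, shifted by one and tensored with $\R$. It is $2$-connective and $H_i\Theta(Z)=\pi_i(Z)\otimes\R$ for $i\ge2$. The functor $\Theta$ commutes with finite limits in degrees $\ge2$, and it preserves fibre sequences of simply connected spaces. For any compact $4$-manifold put
$$
F(X)=\Theta(B\Diff_\partial(X)).
$$
This is covariant for embeddings of codimension zero.

For a region $X$ define a simplicial set $\tilde B(X)$. A simplex is a smooth bundle $Y'\to\Delta^j$ with fibre $Y$ and with a structure, both identified with the product outside a compact set $K$ in the interior of $X$. It comes with two more pieces of data:
\begin{enumerate}
\item a continuous chain map $f\colon\Omega(Y)\to\Omega(Y')$ with $f(1)=1$, such that $f(\alpha)=\alpha$ outside $K$, and everywhere if $\alpha$ vanishes near $K$;
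\item a fibrewise propagator $\kappa$ with $d\kappa=(f\otimes f)\tau$, equal to $\kappa_0$ outside a compact subset of $X_{(1)}\times X_{(1)}$.
\end{enumerate}
The base point is $(\mathrm{id},\kappa_0)$. The map $f$ replaces the collapse map of \cite{Ma}. Put $\tilde F(X)=\Theta(\tilde B(X))$.

\begin{prop}
Suppose $X$ has no homology above degree $c$, where $c$ is $2$ or $3$. Then the fibre of $\tilde B(X)\to B\Diff_\partial(X)$ has no rational homotopy in degrees $\ge c$. Hence the cofibre of $\tilde F(X)\to F(X)$ has no homology above degree $c$.
\label{choices}
\end{prop}

\begin{proof}
Forgetting $\kappa$, then $f$, then the structure gives three Kan fibrations. Note that $H^j(X,\partial X)=0$ for $j<4-c$. So the space of structures has no rational homotopy above degree $c-1$, as in Subsection~\ref{integrals}. The choices of $f$ are a torsor over $0$-cocycles of a complex with cohomology $\bar H_*(X)\otimes H^*(X,\partial X)$, and have no homotopy above degree $2c-4$. The choices of $\kappa$ are a torsor over $3$-cocycles of a complex computing the symmetric part of $H^*(X,\partial X)^{\otimes2}$, and have no homotopy above degree $2c-5$.
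\end{proof}

For a simplex of $\tilde B(X)$ put
$$
J(\Gamma,\alpha)=\int_{C_v(Y'/\Delta^j)}f^{\otimes h}(\alpha)\prod_{\text{edges}}\kappa\;-\;I_0(\Gamma,\alpha)\ \in\ \Omega(\Delta^j).
$$
The two integrands agree unless all vertices lie in $X_{(e+1)}$, so the difference is defined on $\cV(X)$. Both integrals satisfy Stokes' formula. Subtracting, we get
$$
dJ=J\circ d+(J\otimes J)\delta.
$$
Thus we have a pointed map $\tilde B(X)\to\MC(\g(X))$ to the Maurer--Cartan space, natural in $X$. We use smooth forms on simplices; induction on the central series shows that polynomial forms give an equivalent space. The universal cover of $\MC(\g)$ has the truncation of $\g$ as its Lie model, naturally in $\g$ (see \cite{Q, Be}). So we obtain natural maps
\begin{equation}
F(X)\longleftarrow\tilde F(X)\longrightarrow G(X).
\label{collapse}
\end{equation}

\subsection{Evaluation}

Let $\omega$ be a global propagator such that $\sigma=\omega-\kappa_0$ is smooth near $X\times X$. Changing $\kappa_0$ away from $X$, we may assume that $\sigma$ is smooth on $Y^2$. Let $p_1,\dots,p_k$ be points outside $X_{(e_0+3)}$, and interpret the label $p_i$ as the form $\omega(p_i,\cdot)$.

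Take a Maurer--Cartan element $J$ and a graph of $\cA(k)$ with at most $e_0$ edges. Write each edge as $\kappa_0+\sigma$, regard the forms $\sigma$ and the labels as a decoration, and apply $I_0+J$ to each component of the graph of $\kappa_0$-edges. Send the symbols to zero. The terms in which $J$ is applied to given components add up to a convergent integral over the other vertices, joined to each other by $\omega$. Only these other vertices can approach $\infty$ or the marked points, and those faces are as in Proposition~\ref{stokes}. The remaining terms of Stokes' formula are supplied by the Maurer--Cartan equation for $I_0+J$. So we get a morphism of dg algebras.

If $J$ comes from $\tilde B(X)$, this morphism is the integral of Subsection~\ref{integrals} for the forms $f(\eta)$ and the propagator $\kappa+(f\otimes f)\sigma$. Its effect on absolute and relative homotopy groups of Maurer--Cartan spaces is given by the part linear in $J$. This part is a chain map
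$$
\ev^*\colon\cL(k)\to\cV(X),
$$
which we use only in weights $\le w_0$. It sends a graph to a sum of its connected subgraphs, with hairs at all the other half-edges of their vertices. In particular it does not increase the weight or the number of edges. Denote its dual by $\ev$.

\begin{prop}
Let $X$ be obtained from $\bar Y$ by removing a collar and $k$ balls with centres $p_i$. Then $\gr_w\ev^*$ is a quasi-isomorphism in positive degrees for $1\le w\le w_0$.
\label{evaluation}
\end{prop}

\begin{proof}
The labels give an isomorphism $H^2(N)\oplus\R^k\cong\bar H^*(X)$, and $[\tau]=\tau_N$. The only term of $\ev^*\Gamma$ with as many edges as $\Gamma$ is $\Gamma$ itself. So on the first page of the spectral sequence of Proposition~\ref{weights} the map is the inclusion of the stable graphs.
\end{proof}

\subsection{Arcs}

For a region $X\subset N^\circ$ let $\bar F(X)$ and $\bar G(X)$ be the fibres of $\tilde F(X)\to\tilde F(N^\circ)$ and $G(X)\to G(N^\circ)$. Let $\cE(X)$ be the cofibre of $\bar F(X)\to\bar G(X)$.

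We need the theorem of Goodwillie and Klein \cite{GK} in the following case. If $A_0,\dots,A_u$, $u\ge1$, are disjoint unions of neat arcs in a compact $4$-manifold $Z$, then the cube $R\mapsto\Emb_\partial(\bigcup_{r\in R}A_r,Z)$ is $u$-cartesian. Normal framings do not change its total fibre.

\begin{prop}
Fix $u\ge2$ and let $w_0$ be large compared with $u$. If $X$ is obtained from $N^\circ$ by removing a collar and neighbourhoods of finitely many disjoint neat arcs, then $H_i\cE(X)=0$ for $6\le i<u$.
\label{arcs}
\end{prop}

\begin{proof}
Suppose first that $k$ balls are removed instead of arcs. Marking their centres maps the fibre of $\tilde B(X)\to\tilde B(N^\circ)$ to $\Conf_k(Y)$. For $B\Diff_\partial$ the corresponding fibre is the space of framed configurations. So by Proposition~\ref{choices} this map is a rational isomorphism on $\pi_i$ for $i\ge5$. By Proposition~\ref{stokes} the composite
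$$
H_i\bar F(X)\to H_i\bar G(X)\xrightarrow{\ \ev\ }\pi_i\langle\cA(k)\otimes_{\cA(0)}\R\rangle
$$
is then an isomorphism for $5\le i<w_0/2-2$. The second arrow is an isomorphism in this range by Proposition~\ref{evaluation}. Indeed, the symbols and the weights $\le0$ contribute only in degrees $\le3$, and stable graphs of weight $>w_0$ have degree $>w_0/2$. Thus $H_i\cE(X)=0$ for $6\le i<w_0/2-2$.

Now let arcs be removed. Their neighbourhoods are $3$-handles attached to $X$. In each handle choose $u+1$ disjoint thickened copies of the core, and for $R\subset[u]$ let $X_R$ be the union of $X$ with the copies indexed by $R$. For $R\ne\emptyset$ the region $X_R$ is of the kind just treated. Hence $\lim_{R\ne\emptyset}\cE(X_R)$ has no homology in degrees $6\le i<u$.

By isotopy extension, the fibre of $B\Diff_\partial(X_R)\to B\Diff_\partial(X_{[u]})$ is a union of components of the space of framed embeddings of the cocores of the missing copies. By the theorem quoted above and Proposition~\ref{choices}, $\tfib_R\tilde F(X_R)$ has no homology in degrees $3\le i<u$. By Proposition~\ref{cubes} neither has $\tfib_RG(X_R)$. So $\tfib_R\cE(X_R)$ has none in degrees $4\le i<u$, and the claim follows.
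\end{proof}

\section{Descent}
\label{descent}

\subsection{Handles}

Write $S^2=D_+\cup D_-$. The complement of a ball in $S^2\times S^2$ is
$$
W=(S^2\times D_-)\cup(D_+\times D_+).
$$
Choose disjoint small discs $d_0,\dots,d_n$ inside $D_-$ and $d'_0,\dots,d'_m$ inside $D_+$. For $S\subset[n]$ and $T\subset[m]$ put
$$
W_{S,T}=\Big(\big(S^2\setminus\bigcup_{s\in S}\mathring d_s\big)\times D_-\Big)\cup\bigcup_{t\in T}(d'_t\times D_+)\subset W.
$$
So $S$ makes holes in the first sphere, and $T$ adds parallel copies of the second $2$-handle. Let $N^\circ$ be the boundary connected sum of $M^\circ$ with $g$ copies of $W$, performed along small balls in $D_-\times\partial D_-$ away from the holes. Replacing each copy of $W$ by $W_{S,T}$, we obtain $X_{S,T}\subset N^\circ$. We write $X_T=X_{\emptyset,T}$. Note that
$$
X_\emptyset=M^\circ\,\natural\,g(S^2\times D^2)
$$
embeds in $M^\circ$.

For a functor $\Phi$ of $T$ with values in complexes put
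$$
\Tot_k\Phi=\lim_{\emptyset\ne T\subset[k]}\Phi(T),
$$
and let $P_m\Phi$ be the fibre of $\Tot_m\Phi\to\Tot_2\Phi$. The functor $P_m$ kills constant diagrams.

Join $d'_0,\dots,d'_{k-1}$ to $d'_k$ by disjoint bands in $D_+$. The product of a band with $D_+$ is a $3$-handle. Let $Z_S$ be the union of $X_{S,[k]}$ with all these handles, and let $A_t$ be the union of the $g$ cocores corresponding to the $t$-th band. For $Q\subset[k-1]$ let $Z_S\setminus A_Q$ be the complement of the handles indexed by $Q$. Up to a collar $Z_\emptyset$ is $N^\circ$.

\begin{prop}
Let $\Phi$ be a functor on these manifolds which inverts isotopy equivalences. The fibre of $\Tot_k\Phi(X_{S,\bullet})\to\Tot_{k-1}\Phi(X_{S,\bullet})$ is, naturally in $S$,
$$
\Sigma^{-k}\tfib_{Q\subset[k-1]}\Phi(Z_S\setminus A_Q)\simeq\Sigma^{-k}\tcof_{T\subset[k-1]}\Phi(X_{S,T\cup\{k\}}).
$$
\label{layers}
\end{prop}

\begin{proof}
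Splitting the limit according to whether $k\in T$ identifies the fibre with $\tfib_{T\subset[k-1]}\Phi(X_{S,T\cup\{k\}})$, which is the right side. In the $t$-th direction of this cube we add the $2$-handles $d'_t\times D_+$. Adding the $t$-th band afterwards cancels them. If a composite $C\to C'\to C''$ is an equivalence, then the fibre of the first map is $\Sigma^{-1}$ of the fibre of the second. Apply this in each of the $k$ directions.
\end{proof}

\subsection{Holes}

For $|S|\ge2$ the manifold $Z_S$ is not simply connected, so we cannot compare it with graphs. The next proposition says that we do not have to.

\begin{prop}
The cofibre of $\colim_{S\ne\emptyset}P_mF(X_{S,\bullet})\to P_mF(X_{\bullet})$ is $n$-connective.
\label{holes}
\end{prop}

\begin{proof}
By Proposition~\ref{layers} it suffices to show that $\tcof_S\tfib_QF(Z_S\setminus A_Q)$ is $(k+n)$-connective for $k\ge3$. Consider the space of Brunnian arcs
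$$
\Br_k(Z)=\tfib_{Q\subset[k-1]}\Emb_\partial\Big(\bigcup_{t\in Q}A_t,Z\Big).
$$
Isotopy extension gives a natural map $\Theta\Br_k(Z_S)\to\tfib_QF(Z_S\setminus A_Q)$ which is an isomorphism on homology in degrees $\ge2$. The target is $2$-connective, being a total cofibre by Proposition~\ref{layers}. So this map is an equivalence.

We use the embedding calculus tower \cite{We, GW}. It converges for arcs in any $4$-manifold. For $j\ge2$ its $j$-th layer is a product of copies of $\Omega^j\Lambda_j(Z)$, one for each way to distribute $j$ unordered points among the arcs. Here
$$
\Lambda_j(Z)=\tfib_{P\subset\{1,\dots,j-1\}}(Z\setminus P)
$$
is the total fibre of the cube of complements of $j-1$ points. This description is natural for inclusions of manifolds containing $Z_{[n]}$. In the tower of $\Br_k$ only the distributions meeting every $A_t$ remain, so $j\ge k$.

Since $Z$ has boundary, $Z\setminus P\simeq Z\vee\bigvee_PS^3$. The fibre of $Z\setminus P\to Z$ is therefore $\Sigma(\Omega Z_+\wedge\bigvee_PS^2)$, naturally in $P$ and $Z$. Its Lie model is the free Lie algebra on $\bigoplus_P\Sigma^2C_*(\Omega Z)$. The total fibre consists of the words containing every letter. So $\Lambda_j(Z)$ is $(2j-2)$-connected by the Hilton--Milnor theorem, and $\Theta\Lambda_j(Z)$ is naturally a sum of direct summands of the complexes
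$$
\Sigma^{2r+1}C_*(\Omega Z)^{\otimes r},\qquad r\ge j-1.
$$
As $j\ge k\ge3$, all layers are simply connected. This is the reason for discarding $\Tot_2$. It follows that $\Theta$ takes the tower to a convergent tower of complexes with layers sums of $\Sigma^{-j}\Theta\Lambda_j(Z)$.

The space $Z_S$ is obtained from $Z_{[n]}$ by attaching $2$-cells, $g$ of them for each $s\notin S$. Attach the corresponding $1$-cells freely to the monoid $\Omega Z_{[n]}$. The result is grouplike and has classifying space $Z_S$, so it is $\Omega Z_S$. Hence $C_*(\Omega Z_S)$ is obtained from $C_*(\Omega Z_{[n]})$ by freely adjoining generators of degree one, compatibly in $S$. The complex $\tcof_SC_*(\Omega Z_S)^{\otimes r}$ is spanned by the $r$-tuples of words which contain a generator for every $s\in[n]$. It is $(n+1)$-connective for all $r$.

So the $j$-th layer contributes to the total cofibre only in degrees at least $(2j-1)-j+(n+1)\ge k+n$.
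\end{proof}

\subsection{Dual spheres}

Let $C_k(S)$ be the cofibre of $F(X_{S,\emptyset})\to\Tot_kF(X_{S,\bullet})$. The following is the form of the light bulb trick that we need.

\begin{prop}
For $S\ne\emptyset$ the map $C_k(S)\to C_{k-1}(S)$ is zero on homology.
\label{bulb}
\end{prop}

\begin{proof}
We have $C_k(S)=\Sigma\tfib_{T\subset[k]}F(X_{S,T})$. So it suffices to find a left inverse of
$$
\tfib_{T\subset[k-1]}F(X_{S,T})\to\tfib_{T\subset[k-1]}F(X_{S,T\cup\{k\}}).
$$
Take $s\in S$ and an arc $\gamma\subset S^2$ from $\partial d'_k$ to $\partial d_s$ which avoids the other discs and the place of the connected sum. The sphere
$$
(\gamma(0)\times D_+)\cup(\gamma\times\partial D_-)\cup(\gamma(1)\times D_-)
$$
lies in the boundary of $W_{S,T\cup\{k\}}$ for every $T$ and runs once over the handle $d'_k\times D_+$. Attach a $3$-handle along it in each copy of $W$. It cancels this $2$-handle, so the inclusion of $X_{S,T}$ in the resulting manifold is an isotopy equivalence. The construction is natural in $T$ and gives the left inverse.
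\end{proof}

\begin{theorem}
Let $q\ge2$, $m'\ge2$ and $m=m'+q+2$. Suppose that a class in $H_q\Tot_mF(X_\bullet)$ vanishes in $H_q\Tot_2F(X_\bullet)$. Then its image in $H_q\Tot_{m'}F(X_\bullet)$ comes from $\pi_q(B\Diff_\partial(X_\emptyset))\otimes\R$.
\label{lifting}
\end{theorem}

\begin{proof}
Take $n=q+1$. The class lifts to $P_mF(X_\bullet)$, and by Proposition~\ref{holes} to $\colim_{S\ne\emptyset}P_mF(X_{S,\bullet})$. So it comes from a class $y$ in the homology of $\colim_{S\ne\emptyset}\Tot_mF(X_{S,\bullet})$.

The filtration of $\colim_{S\ne\emptyset}C_k(S)$ by $|S|$ has length $n+1$. By Proposition~\ref{bulb} each step from $k$ to $k-1$ lowers the induced filtration on homology. After $m-m'=n+1$ steps the image of $y$ in the homology of $\colim_{S\ne\emptyset}C_{m'}(S)$ is zero. Hence at stage $m'$ the class $y$ comes from $\colim_{S\ne\emptyset}F(X_{S,\emptyset})$, which maps to $F(X_\emptyset)$.
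\end{proof}

\section{Realization}

\subsection{Graph homology}

\begin{theorem}
Let $M$ be a closed simply connected smooth $4$-manifold and $q\ge3$. The image of
$$
I\colon\pi_q(B\Diff_\partial(M^\circ))\otimes\R\to\bigoplus_w\GH_{w,q}(M)
$$
contains $\bigoplus_{w\ge q+2}\GH_{w,q}(M)$. The cokernel has dimension at most $C^q$, where $C$ depends only on $b_2(M)$.
\label{main}
\end{theorem}

\begin{proof}
Choose $g$ so that Proposition~\ref{stable} holds in weights $\le2q+4$ for all ranks $\ge2g$. Put
$$
m'=2q+2,\qquad m=m'+q+2,\qquad u=q+2m+1,
$$
and let $N=M\#g(S^2\times S^2)$. Embed $X_\emptyset$ in the interior of $M^\circ$ so that its first summand becomes a copy $M'$ of $M^\circ$ with a collar removed. The structure and the propagator $\omega_M$ fixed on $M$ restrict to a neighbourhood of $X_\emptyset$. The structure extends over the $2$-handles to $N^\circ$. By Proposition~\ref{propagator} there is a global propagator $\omega_N$ whose difference with $\omega_M$ is smooth near $X_\emptyset\times X_\emptyset$. Choose $w_0$, $e_0$ and $\varepsilon$ as in Section~\ref{local}, and let $\kappa_0$ be a cut-off of $\omega_N$.

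The maps (\ref{collapse}) are now defined for regions in $N^\circ$. On $X_\emptyset$ we also have the evaluation $\ev_M$ given by $\omega_M$. By Proposition~\ref{choices} and since $q\ge3$, the map $\tilde F\to F$ is an isomorphism on $H_q$ for $X_\emptyset$ and for all $\Tot_k$. The composite
$$
H_qF(X_\emptyset)\cong H_q\tilde F(X_\emptyset)\to H_qG(X_\emptyset)\xrightarrow{\ \ev_M\ }\bigoplus_w\GH_{w,q}(M)
$$
is the invariant $I$ of the bundle extended to $M^\circ$.

Let $\gamma\in\bigoplus_{w\ge q+2}\GH_{w,q}(M)$. By Proposition~\ref{evaluation} for $M'\subset M$, it is the image of a class in $H_qG^{>q+1}(M')$. Push this forward to a class $\tilde\gamma\in H_qG^{>q+1}(X_\emptyset)$. Then $\ev_M\tilde\gamma=\gamma$.

For $T\ne\emptyset$ the region $X_T$ has reduced cohomology only in degree $2$, and its intersection form has rank at least $2g$. By Propositions~\ref{stable} and~\ref{weights}, the weights from $q+2$ to $2q+4$ contribute no homology in degrees $0\le i\le q+2$. By (\ref{degree}) neither do the larger weights. As $\Tot_2$ lowers degrees by at most two,
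$$
H_q\Tot_2G^{>q+1}(X_\bullet)=0.
$$
So the image of $\tilde\gamma$ in $H_q\Tot_mG(X_\bullet)$ lifts to $H_qP_mG(X_\bullet)$.

The cofibre of $P_m\tilde F(X_\bullet)\to P_mG(X_\bullet)$ is $P_m\cE(X_\bullet)$. By Proposition~\ref{layers}, its homology in degree $q$ is built from subquotients of the groups $H_i\cE(Z_\emptyset\setminus A_Q)$ with $q+3\le i\le q+2m$. These vanish by Proposition~\ref{arcs}. So the class lifts further to $H_qP_m\tilde F(X_\bullet)$. Theorem~\ref{lifting} now gives $z\in H_qF(X_\emptyset)$ with the same image in $H_q\Tot_{m'}G(X_\bullet)$ as $\tilde\gamma$.

By Proposition~\ref{cubes}(1), the map $G(X_\emptyset)\to\Tot_{m'}G(X_\bullet)$ is an equivalence modulo $G^{>2q}$. So $z$ and $\tilde\gamma$ have the same image in the homology of $G(X_\emptyset)/G^{>2q}(X_\emptyset)$. Stable graphs of degree $q$ have weight at most $2q$, so on $H_q$ the map $\ev_M$ factors through this quotient. Therefore $I(z)=\gamma$.

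The bound on the cokernel follows from Proposition~\ref{top} below.
\end{proof}

\begin{example}
For $M=S^4$ there are no hairs. Graph homology then vanishes unless $v\ge\ell+1$ \cite{Wi}, that is, unless $q\le w-2$. So in this case $I$ is onto for $q\ge3$.
\label{sphere}
\end{example}

\subsection{Diffeomorphism groups}

\begin{theorem}
Let $M$ be a closed simply connected smooth $4$-manifold and $\alpha<1/2$. Then $\dim\pi_q(\Diff(M))\otimes\Q>q^{\alpha q}$ for infinitely many $q$. The same holds for the kernel of the map to the rational homotopy groups of the monoid of homotopy equivalences of $M$.
\label{growth}
\end{theorem}

\begin{proof}
Take $\max(\alpha,0)<\beta<1/2$. By Propositions~\ref{top} and~\ref{euler}, for infinitely many $w$ there is $q$ with $w/2\le q\le w-2$ and
$$
\dim\GH_{w,q}(M)\ge(w^{\beta w}-C^w)/w.
$$
By Theorem~\ref{main} this bounds the rank of $\pi_qB\Diff_\partial(M^\circ)$ from below. The kernel of $\pi_qB\Diff_\partial(M^\circ)\to\pi_{q-1}\Diff(M)$ is a quotient of $\pi_q$ of the frame bundle of $M$. The ranks of the homotopy groups of $M$ grow at most exponentially. Hence so do those of its frame bundle and of its space of self-maps. Both claims follow.
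\end{proof}

\begin{example}
By Moser's theorem, the component of the Fubini--Study form in the space of cohomologous symplectic forms on $\mathbb{CP}^2$ is an orbit of the identity component of $\Diff(\mathbb{CP}^2)$. The stabilizer is homotopy equivalent to $PU(3)$ \cite{Gr}. So the rational homotopy groups of this space of symplectic forms satisfy the same lower bound.
\end{example}

\section*{Appendix}

Here we prove the two estimates used above. Put $H=H^2(M)$ and $b=\dim H$. The letter $C$ denotes constants depending only on $b$.

\begin{prop}
We have $\GH_{w,q}(M)=0$ for $q>w+1$, and $\dim\GH_{w,q}(M)\le C^w$ for $q\ge w-1$.
\label{top}
\end{prop}

\begin{proof}
We adapt an argument of \cite{LT, Wi}. Filtering by loop order, we may replace $\tau_M$ by zero. Graphs without hairs contribute nothing, by Example~\ref{sphere}. The rest of the complex is a direct summand of $H\otimes\cC'$, where $\cC'$ consists of graphs with exactly one hair carrying a special label $*$ of degree two and the others labelled by $H$.

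Let $Q(k)$ be the indecomposables of $\cA(k)\otimes_{\cA(0)}\R$. Draw a monomial with its marked vertices, and let $\lambda$ be twice the number of its edges, minus twice the number of unmarked vertices, plus the number of labels from $H$. This grading is multiplicative and is preserved by the differential. The classes of Proposition~\ref{fibre} other than $1$ have degree $\lambda+1$. So all their products and higher products vanish, and the homotopy Lie algebra of $\cA(k)\otimes_{\cA(k-1)}\R$ is free on $b+k-1$ generators. By induction on $k$, the cohomology of $Q(k)$ in grading $\lambda$ lies in degree $\lambda+1$. For $k\le3$ it has dimension at most $C^\lambda$.

The complexes $Q(k)$ form a functor on finite pointed sets: maps merge the marked vertices, and a generator meeting the base point is zero. Evaluate it on the simplicial circle, and take the normalized total complex, in which $Q(k)$ is shifted down by $k$. Send a generator in which all marked vertices are univalent to the graph with labels $*$ in their place, with the Koszul sign, and send the others to zero. This is a chain map to the sum of the complex of graphs with at least one label $*$ and the span of the symbols $\eta(*)$, which have degree one. Filter by the number of unmarked vertices. A generator with $r$ half-edges at marked vertices then gives the reduced chains of $(S^1)^{\wedge r}$, so the map is a quasi-isomorphism.

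The summand $\cC'$ in weight $w$ has $\lambda=w+1$. Hence its cohomology in degree $q$ is a subquotient of the cohomology of $Q(k)$ in this grading, with $k=w+2-q$. This gives both claims.
\end{proof}

\begin{prop}
Let $\chi_w=\sum_q(-1)^q\dim\GH_{w,q}(M)$. For each $\beta<1/2$ we have $|\chi_w|>w^{\beta w}$ for infinitely many $w$.
\label{euler}
\end{prop}

\begin{proof}
Let $z_\ell$ be the symmetric function recording, for all $h$, the $S_h$-equivariant Euler characteristic of the complex of stable graphs of loop order $\ell$ with $h$ numbered hairs, graded by the number of edges. Put $P_j=1+p_j$, where $p_j$ now denotes a power sum. For $\ell\ge2$ the formula of \cite{CFGP}, conjectured by Zagier, reads
$$
z_\ell=\sum\frac{(-1)^{k-r}(k-1)!\,B_r\,m^{r-1}}{r!\,P_m^k}\prod_{p\mid(m,d_1,\dots,d_s)}\Big(1-\frac1{p^r}\Big)\prod_{i=1}^s\frac{(\mu(m/d_i)P_{d_i})^{a_i}}{a_i!}.
$$
Here $B_r$ are the Bernoulli numbers, $\mu$ is the M\"obius function and $p$ runs over primes. The sum is over $k,m\ge1$, $r,s\ge0$, proper divisors $d_1<\dots<d_s$ of $m$, and $a_i\ge1$, such that
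$$
\sum a_i+r=k+1,\qquad\sum a_id_i+\ell-1=km.
$$
The series $\sum\chi_wx^w$ is obtained from $\sum_\ell x^{2\ell-2}z_\ell$ by the substitution $p_j=bx^j$. Trees and one-loop graphs contribute at most $C^w$ to $|\chi_w|$.

Consider the terms with $m\ge2$. As $d_i\le m/2$, we have $m(k+r-1)\le2(\ell-1)$. With $r\le k+1$ this gives $r\le(\ell+1)/2$. It also gives $m\le2\ell$, unless $k=1$ and $r=0$. In that case $\ell-1=m-d-d'$ is positive for two proper divisors $d$, $d'$, so $m\le6\ell$. In all cases $km\le8\ell$. Therefore the number of terms, the factor $m^{r-1}$, and
$$
\frac{(k-1)!}{r!\prod a_i!}\le(s+1)^{k+1}\le m^{k+1}
$$
are all at most $C^\ell$, while $|B_r|\le C^\ell\ell^{\ell/2}$. On the circle $|x|=1/(2b+2)$ we have $1/2\le|P_j|\le3/2$. By Cauchy's estimate and $\ell\le w/2+1$, these terms contribute at most $C^ww^{w/4}$ to $|\chi_w|$.

The terms with $m=1$ add up to
$$
-\sum_{\ell\ge2}\frac{B_\ell}{\ell(\ell-1)}\,t^{2\ell-2},\qquad t=\frac{x}{\sqrt{1+bx}}.
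$$
Suppose the claim fails for some $\beta$, which we may take in $[1/4,1/2)$. Then the coefficient of $x^w$ in this series is at most $C^ww^{\beta w}$. Since $x$ is a convergent power series in $t$ without constant term, the coefficient of $t^w$ satisfies a bound of the same form. This contradicts $|B_\ell|\ge\ell!/(2\pi)^\ell$ for even $\ell$.
\end{proof}

\end{document}
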